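\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{conj}{Conjecture}
\newenvironment{reminder}[1]{\smallskip\noindent{\bf Reminder of #1.}\em}{\smallskip}
\def\eps{\varepsilon}
\def\Ot{\tilde O}
\def\DD{\mathcal D}
\def\F{\mathbb F}
\def\Z{\mathbb Z}
\def\wt{\mathrm{wt}}
\def\acc{\mathit{acc}}

\begin{document}
\title{Barely superlinear conjectures imply strong lower bounds\\ for dynamic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\small
Abboud and Vassilevska Williams derived lower bounds for dynamic problems from five conjectures. Two of these, on $3$SUM and APSP, were recently refuted. A third, on triangle detection, gave an exponent that may be arbitrarily small. We show that strong bounds follow as soon as these static problems need superlinear time. For dynamic $st$-reachability, strong connectivity, bipartite perfect matching and related problems on $m$-edge graphs, we prove:
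\begin{enumerate}
\item If triangle detection needs $m^{1+\delta-o(1)}$ time, then after $O(m^{1+\delta-\eps})$ preprocessing, updates or queries need $m^{1/2+\delta-o(1)}$ time. The previous exponent was $2\delta$. No combinatorial black-box reduction can beat $1/2+\delta$ unless the Boolean matrix multiplication conjecture fails.
\item If $3$SUM needs $n^{1+\delta-o(1)}$ time, or APSP needs $n^{2+2\delta-o(1)}$ time, then with the same preprocessing they need $m^{\delta-o(1)}$ time.
\item After almost linear preprocessing they need $m^{1-o(1)}$ time, if triangle detection is superlinear for every polynomial degree bound, or if meet-in-the-middle is optimal for $k$-SUM with even $k$.
\end{enumerate}
The main step reduces triangle detection to $O(\sqrt m)$ reachability queries in one graph of size $m^{1+\eta}$, for any $\eta>0$.
\end{abstract}

\section{Introduction}
A dynamic algorithm keeps the answer to a question up to date while its input changes. For several basic questions, such as whether $s$ can reach $t$ in a sparse directed graph, nothing polynomially better than recomputation is known. Following P\v{a}tra\c{s}cu~\cite{Pat10}, Abboud and Vassilevska Williams~\cite{AV14} explained this by reductions from five conjectures. These concern $3$SUM, all pairs shortest paths (APSP), triangle detection, combinatorial Boolean matrix multiplication (BMM), and satisfiability (SETH).

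Four of the five say that a textbook algorithm has the best possible exponent. Such statements are fragile. Alman and Vassilevska Williams~\cite{AV26} refuted two of them by solving $3$SUM in $O(n^{1.9992})$ time and APSP in $O(n^{2.9995})$ time. The Triangle conjecture is different, since it only denies an almost linear time algorithm. We state it first, followed by three conjectures of the same kind. All refer to bounded-error randomized algorithms on a word RAM with logarithmic word size, and to polynomially bounded integers.

\begin{conj}[Triangle~\cite{AV14}]\label{c:tri}
For some $\delta>0$, detecting a triangle in an $m$-edge graph takes $m^{1+\delta-o(1)}$ time.
\end{conj}
\begin{conj}[Low degree Triangle]\label{c:low}
For every $\gamma>0$ there is a $\delta>0$ such that detecting a triangle in an $m$-edge graph of maximum degree at most $m^\gamma$ takes $m^{1+\delta-o(1)}$ time.
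\end{conj}
\begin{conj}[Superlinear APSP]\label{c:apsp}
For some $\delta>0$, APSP on $n$ vertices takes $n^{2+2\delta-o(1)}$ time.
\end{conj}
\begin{conj}[Superlinear $3$SUM]\label{c:sum}
For some $\delta>0$, $3$SUM on $n$ integers takes $n^{1+\delta-o(1)}$ time.
\end{conj}

In~\cite{AV14}, the weak assumption in Conjecture~\ref{c:tri} led to a weak conclusion: $m^{2\delta-o(1)}$ time per operation for dynamic reachability. We raise this to $m^{1/2+\delta-o(1)}$, with the same allowance for preprocessing. Thus a $\sqrt m$ lower bound holds however small $\delta$ is. We also replace the two refuted theorems of~\cite{AV14} by theorems that apply to every $\delta>0$, and we obtain the optimal bound $m^{1-o(1)}$ from Conjecture~\ref{c:low}.

One would like to have $m^{1-o(1)}$ from Conjecture~\ref{c:tri} alone, and with arbitrary polynomial preprocessing. We do not achieve this. We show that a black-box proof of either strengthening, valid for all $\delta$, would refute the conjecture itself.

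\paragraph{Organization.}
Section~\ref{s:prior} compares our results with earlier ones, Section~\ref{s:tech} outlines the proofs, and Section~\ref{s:conj} discusses the conjectures. Section~\ref{s:formal} states the theorems. Section~\ref{s:prelim} reduces a static reachability problem to the dynamic problems, and Section~\ref{s:sim} contains the main construction. Sections~\ref{s:tri}, \ref{s:apsp} and~\ref{s:sum} apply it to Triangle, APSP and $3$SUM. Section~\ref{s:limit} proves the limits of black-box reductions.

\section{Prior work and our results}\label{s:prior}
Table~\ref{t:res} summarizes the bounds. Theorem numbers of~\cite{AV14} refer to the arXiv version.

\paragraph{Reachability, strong connectivity and perfect matching.}
These problems ask, under edge updates, whether a fixed vertex $s$ reaches a fixed vertex $t$ ($st$-Reach), whether a digraph is strongly connected (SC), and whether a bipartite graph has a perfect matching (BPMatch). We know of no earlier improvement of the exponent $2\delta$ in~\cite[Theorem~5.3]{AV14} under Conjecture~\ref{c:tri}.

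Higher bounds have come from assumptions that fix an exponent. The online matrix-vector conjecture excludes $O(m^{1/2-\eps})$ updates together with $O(m^{1-\eps})$ queries~\cite{HKNS15}. Hinted variants of it give bounds for dense graphs~\cite{BNS19}. The $k$-Cycle hypothesis~\cite{AHRVW19,GVW20} gives $m^{1-o(1)}$, and so does the combinatorial $4$-Clique hypothesis for combinatorial algorithms~\cite{JX22}. These results allow more preprocessing than ours, and they are incomparable with ours.

The $3$SUM reduction of~\cite[Theorem~5.2]{AV14} was later sharpened and extended to APSP~\cite{KPP16,VX20}. It builds a graph with $n^{3/2}$ edges, so it says nothing under Conjecture~\ref{c:sum} when $\delta\le 1/2$. Our graph has almost linear size. For the three problems above, $\delta=1/2$ already gives every bound that was derived in that theorem from $\delta=1$.

\paragraph{The SETH-hard problems.}
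Theorem~5.1 of~\cite{AV14} treats several harder problems: counting the vertices reachable from a source (\#SSR), deciding whether there are more than two strong components (SC2), distinguishing two strong components from more than a given constant number (AppxSCC), finding the size of the largest one (MaxSCC), and deciding whether all of a set $S$ reaches all of a set $T$ ($ST$-Reach). All our graph bounds apply to them, so they stay hard even if SETH fails. Abboud, Vassilevska Williams and Yu~\cite{AVY15} obtained results of this type from the $3$SUM and APSP conjectures in their refuted forms.

\paragraph{Shortest paths and weighted matching.}
Roditty and Zwick~\cite{RZ04} reduced APSP to partially dynamic single source shortest paths. Theorem~5.4 of~\cite{AV14} extended this to the weighted $st$-distance ($st$-SP) and to maximum weight bipartite matching (BWMatch). Our bounds hold for the amortized partially dynamic versions of both. Our reductions from APSP also remove the weights, so they apply to $st$-Reach.

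\paragraph{Pagh's problem.}
In PP, an update adds the intersection of two stored sets to a collection of at most $k$ sets, and a query tests membership. In $\emptyset$-PP a query tests emptiness. The Triangle bound of~\cite{AV14} for PP required $\delta>1/3$. We remove this condition, and we raise the query exponent from $\delta$ to $1/2+\delta$ for both problems.

\paragraph{What is not covered.}
We do not improve the bounds of~\cite{AV14} for undirected subgraph connectivity, subset union, diameter, or matchings without short augmenting paths.

\begin{table}[t]\centering\small
\begin{tabular}{|l|c|c|c|}\hline
Assumption & Preprocessing & Operation, in~\cite{AV14} & Operation, here\\\hline
Triangle needs $m^{1+\delta}$ & $m^{1+\delta}$ & $m^{2\delta}$ & $m^{1/2+\delta}$ and $m^{\delta/\delta^*}$\\
APSP needs $n^{2+2\delta}$ & $m^{1+\delta}$ & weighted problems only & $m^{\delta}$\\
$3$SUM needs $n^{1+\delta}$ & $m^{1+\delta}$ & nothing for $\delta\le1/2$ & $m^{\delta}$\\
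Conjecture~\ref{c:low}, or even $k$-SUM & $m^{1+o(1)}$ & -- & $m$\\\hline
\end{tabular}
\caption{Bounds for $st$-Reach, SC and BPMatch. An algorithm that is polynomially faster than the listed time per operation, and than the listed preprocessing (or meets it, in the last row), refutes the assumption. Here $\delta^*=(\omega-1)/(\omega+1)$, where $\omega$ is the matrix multiplication exponent.}\label{t:res}
\end{table}

\section{Description of our techniques}\label{s:tech}
The reduction of~\cite{AV14} spends one query on each vertex, and a sparse graph may have nearly $m$ vertices. We instead give the edges $O(\sqrt m)$ colors and spend one query on each color $x$. A path guesses a second color $y$ and a starting vertex, and then checks that the two edges so specified close a triangle. The check consults $x$, $y$ and $y-x$ many times. However, a graph of almost linear size can remember only a vertex and \emph{one} color.

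\paragraph{Storing two values in the space of one.}
We cut $x$ and $y$ into blocks. After $r$ reads of block $i$, a register holds $y_i+rx_i$. A read guesses $x_i$, deduces $y_i$, and adds the guess to the register. The sum of the guesses and the sum of their squared norms together certify that every guess was right. This convexity argument goes back to Behrend~\cite{Beh46}. It underlies the unique path constructions of~\cite{Hes03,CE06}, and related ideas appear in the reductions of~\cite{ALW14,TY26}.

\paragraph{Looking up a table with no room for the address.}
A lookup needs all blocks of its address at once. We borrow register $i-1$ to hold block $i$ of the address, masked by whatever that register contains. Summing a low degree extension of the table along lines cancels the masks, as in the local decoding of Reed--Muller codes~\cite{BF90}. Borrowing full memory is the idea of catalytic computation~\cite{BCKLS14}, and our evaluation follows the spirit of Cook and Mertz~\cite{CM24}. The difficulty is that a wrong guess can corrupt a borrowed register, which is also the evidence against wrong guesses. Shifting the registers by one breaks this circle: correct reads of register $i$ protect register $i-1$, and the last register is never borrowed.

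\paragraph{Following an edge in place.}
A path cannot hold two vertex names. We arrange that the edges of each color act as a permutation, and we apply it one bit at a time through a Bene\v{s} network~\cite{Ben64}. Each switch setting is one table lookup.

\section{The conjectures}\label{s:conj}
\paragraph{Triangle.}
Alon, Yuster and Zwick~\cite{AYZ97} detect a triangle in $m^{1+\delta^*+o(1)}$ time. This is $m^{4/3+o(1)}$ even if $\omega=2$, so Conjecture~\ref{c:tri} is not known to conflict with optimal matrix multiplication. Conjecture~\ref{c:low} implies Conjecture~\ref{c:tri}. It also fixes no exponent, and we know of no almost linear time algorithm for any $\gamma>0$.

\paragraph{APSP and $3$SUM.}
The refuted conjectures are the cases $\delta=1/2$ of Conjecture~\ref{c:apsp} and $\delta=1$ of Conjecture~\ref{c:sum}. Conjecture~\ref{c:tri} implies Conjecture~\ref{c:sum} with the same $\delta$~\cite{JV16}.

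\paragraph{$k$-SUM.}
Meet-in-the-middle solves $k$-SUM in $\Ot(n^{\lceil k/2\rceil})$ time. This was recently improved for odd $k$~\cite{CIMY26}. To our knowledge the even case is open.

\section{Formal statement of our results}\label{s:formal}
Let $\DD$ be the following list of problems.
\begin{itemize}
\item Fully dynamic $st$-Reach, SC, BPMatch, \#SSR, SC2, AppxSCC, MaxSCC and $ST$-Reach, with amortized time bounds.
\item The incremental and the decremental versions of these, with worst case time bounds.
\item Incremental and decremental $st$-SP and BWMatch, with amortized time bounds.
\end{itemize}
A \emph{$(p,c)$-algorithm} has preprocessing time $O(m^p)$ and update and query time $O(m^c)$.

\begin{theorem}\label{t:tri}
Let $0<\eps<\delta$. Conjecture~\ref{c:tri} is false for this $\delta$ if any of the following holds:
\begin{enumerate}
\item a problem in $\DD$ has a $(1+\delta-\eps,\ \frac12+\delta-\eps)$-algorithm;
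\item $\delta\le\delta^*$ and a problem in $\DD$ has a $(1+\delta-\eps,\ \delta/\delta^*-\eps)$-algorithm;
\item PP or $\emptyset$-PP, with $k$ sets over a universe of size $O(k)$, has preprocessing time $O(k^{1+\delta-\eps})$, amortized update time $O(k^{\delta-\eps})$ and amortized query time $O(k^{1/2+\delta-\eps})$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:opt}
Suppose that a problem in $\DD$ has preprocessing time $m^{1+o(1)}$ and update and query time $O(m^{1-\eps})$ for some $\eps>0$. Then Conjecture~\ref{c:low} is false, and $k$-SUM is in $O(n^{k/2-1/2})$ time for every sufficiently large even $k$.
\end{theorem}

\begin{theorem}\label{t:apsp}
Let $0<\eps<\delta$. If a problem in $\DD$ has a $(1+\delta-\eps,\ \delta-\eps)$-algorithm, then APSP is in $O(n^{2+2\delta-\eps})$ time. If one has a $(1+\delta-\eps,\ \frac12+\delta-\eps)$-algorithm, then the minimum weight of a triangle in an $m$-edge graph can be found in $O(m^{1+\delta-\eps/2})$ time.
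\end{theorem}

\begin{theorem}\label{t:sum}
Let $0<\eps<\delta$. If a problem in $\DD$ has a $(1+\delta-\eps,\ \delta-\eps)$-algorithm, then $3$SUM is in $O(n^{1+\delta-\eps/2})$ time.
\end{theorem}

The preprocessing limits matter. An algorithm that loads its graph by insertions has $p=1+c$. For such an algorithm, Theorem~\ref{t:sum} and the first part of Theorem~\ref{t:apsp} lose nothing, while Theorem~\ref{t:tri} gives only $c\ge\delta$.

\section{Preliminaries}\label{s:prelim}
For dynamic problems, $m$ bounds the number of vertices plus edges at all times. An amortized $(p,c)$-algorithm handles preprocessing and any $j$ operations in $O(m^p+jm^c)$ total time. The notation $\Ot$ hides polylogarithmic factors. Dynamic algorithms may err with probability $1/3$ per query. We fix each operation sequence in advance, so a majority vote over logarithmically many copies makes all answers correct with high probability. For the same reason, our bounds hold with lookahead.

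In \emph{Pair-Reach} we are given a layered digraph, in which every edge goes from a layer to the next one. Its size $M$ is the number of vertices plus edges. We are also given distinct vertices $s_1,\dots,s_Q$ in the first layer and $t_1,\dots,t_Q$ in the last. We must decide for each $i$ whether $s_i$ reaches $t_i$. The next lemma collects reductions that are essentially from~\cite{AV14}.

\begin{lemma}\label{l:dyn}
If a problem in $\DD$ has a $(p,c)$-algorithm with $p\ge1$, then Pair-Reach is in $\Ot(M^p+QM^c)$ time.
\end{lemma}
\begin{proof}
Add two vertices $s,t$. For fully dynamic $st$-Reach, stage $i$ inserts $(s,s_i)$ and $(t_i,t)$, asks a query, and deletes the two edges. For an incremental algorithm, replace the deletions by undoing the memory writes of the stage. For a decremental one, start with a balanced binary out-tree from $s$ to the $s_i$ and a balanced binary in-tree from the $t_i$ to $t$. Stage $i$ deletes the $O(\log Q)$ tree edges branching off the paths to $s_i$ and from $t_i$, asks a query, and undoes its writes.

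By~\cite[Lemmas~6.2 and~6.4]{AV14}, $st$-Reach reduces to BPMatch and to SC with a linear increase in size, preserving the type of each update. The second reduction adds edges $(v,s)$ and $(t,v)$ for all other $v$, and it also works for MaxSCC. For SC2 and AppxSCC, add a constant number of fresh vertices before this reduction and one isolated vertex after it. There are then two components if $s$ reaches $t$, and otherwise each fresh vertex is its own component. For \#SSR, attach to $t$ as many new leaves as there are vertices. $ST$-Reach contains $st$-Reach as a special case.

For $st$-SP, make all edges undirected with weight $1$, and give $\{s,s_i\}$ and $\{t_i,t\}$ weight $i$. Let the layers be $0,\dots,\Lambda$. Suppose that these edges are present exactly for the indices $i,\dots,Q$. Then every $st$-path has weight at least $2i+\Lambda$, and equality is attained if and only if $s_i$ reaches $t_i$ in the digraph. Let $i$ increase for a decremental algorithm and decrease for an incremental one. Finally, \cite[Lemma~6.3]{AV14} reduces $st$-SP to BWMatch with the same guarantees as above. We take its weight offset larger than the total edge weight, so that a maximum weight matching is perfect whenever possible.
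\end{proof}

\begin{lemma}\label{l:pp}
Pair-Reach can be solved with $O(M)$ updates and $Q$ queries of PP or $\emptyset$-PP, starting from $O(Q)$ sets over a universe of size $Q$.
\end{lemma}
\begin{proof}
Let $X_v$ be the set of indices $i$ such that $s_i$ does not reach $v$. If $v$ has no in-neighbor, then $X_v$ is the universe or the complement of a singleton. Otherwise it is the intersection of the sets of its in-neighbors. Build the sets layer by layer, and ask whether $i\in X_{t_i}$. For $\emptyset$-PP, also store the singletons, and test $\{i\}\cap X_{t_i}$ for emptiness.
\end{proof}

We say that a problem with inputs of size $m$ \emph{reduces to $Q$ pairs} if, for every $\eta>0$, it can be solved with high probability in $O(m^{1+\eta})$ time plus $\Ot(1)$ calls to Pair-Reach of size $O(m^{1+\eta})$ with $\Ot(Q)$ pairs. By Lemma~\ref{l:dyn}, a $(p,c)$-algorithm with $p\geq1$ then solves it in time
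\begin{equation}\label{e:time}
O(m^{p+\eta}+Q\,m^{c+\eta})\qquad\text{for every }\eta>0.
\end{equation}

\section{Searching with reachability queries}\label{s:sim}
Fix an integer $d\ge2$ and put $D=d^2$. Hidden constants and logarithmic factors may depend on $d$. Let $B$ be a sufficiently large integer and let $\Sigma=\{0,\dots,B-1\}$. We split $x\in\Sigma^D$ into blocks $x_1,\dots,x_d\in\Sigma^d$. An \emph{address map} is a function
\[\phi(x,y)=\big(\phi^1(x_1,y_1),\dots,\phi^d(x_d,y_d)\big)\in\Sigma^D,\]
where each $\phi^i:\Sigma^d\times\Sigma^d\to\Sigma^d$ is computable in constant time.

A \emph{lookup program} of length $L$ has layers of nodes $V_0,\dots,V_L$, and edges between consecutive layers labeled $0$ or $1$. Each layer $\ell<L$ has an address map $\phi_\ell$, and each of its nodes $u$ has an explicit table $T_u:\Sigma^D\to\{0,1\}$. The program \emph{accepts} $(x,y)$ if some path from $V_0$ to $V_L$ leaves each of its nodes $u\in V_\ell$, $\ell<L$, by an edge labeled $T_u(\phi_\ell(x,y))$. Its size $S$ is the number of nodes plus edges.

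The tables occupy up to $SB^D$ bits, and there are $B^{2D}$ pairs $(x,y)$. The following graph is only slightly larger than the tables.

\begin{theorem}\label{t:sim}
Given a lookup program of size $S$ and length $L\le B^{1/D}$, one can build in $O(SB^{D+10d})$ time a Pair-Reach instance with a pair $(s_x,t_x)$ for each $x\in\Sigma^D$, such that $s_x$ reaches $t_x$ if and only if the program accepts $(x,y)$ for some $y\in\Sigma^D$.
\end{theorem}

\subsection{The construction}
\paragraph{Encoding the tables.}
Choose a prime $q$ with $B^{1/D}\le q=O(B^{1/D})$. Let $\F=\F_q$, $e=d^3+3d^2$, $\kappa=\lfloor(q-2)/e\rfloor$ and $I=\{0,\dots,\kappa\}\subseteq\F$. For large $B$ we have $|I|^e\ge q^{d^3}\ge B^d$, so we can fix an injection $\alpha:\Sigma^d\to I^e$. For each table $T_u$, interpolation on $I^{ed}$ gives a polynomial $P_u:(\F^e)^d\to\F$, of degree at most $\kappa$ in each scalar variable, with
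\[P_u(\alpha(a_1),\dots,\alpha(a_d))=T_u(a_1,\dots,a_d)\qquad\text{for all }a_1,\dots,a_d\in\Sigma^d.\]
We tabulate $P_u$ in $O(q^{ed+2})$ time by extending one variable at a time.

In each of its $d$ vector arguments, $P_u$ has total degree at most $e\kappa\le q-2$. Since $\sum_{\lambda\in\F}\lambda^j=0$ for $0\le j\le q-2$, any polynomial $P$ on $\F^e$ of total degree at most $q-2$ satisfies
\begin{equation}\label{e:line}
\sum_{\lambda\ne0}P(a+\lambda\rho)=-P(a)\qquad\text{for all }a,\rho\in\F^e.
\end{equation}

Let $\Pi=\{0,\dots,Bq^{d+2}-1\}^d\subset\Z^d$. Then $|\Pi|\le q^{d^3+d^2+2d}\le q^e$, so we identify $\Pi$ with a subset of $\F^e$. Both this identification and $\alpha$ are base conversions, computable in constant time.

\paragraph{The machine.}
We describe a nondeterministic machine that runs a fixed sequence of instructions. Its state consists of registers $z_0,\dots,z_d\in\F^e$, integers $E_1,\dots,E_d$, an accumulator $\acc\in\F$, and a program node $u$ or the symbol $\bot$. Our graph has one layer of states before each instruction and one after the last. Its edges are the possible transitions. When a requirement fails, there is no edge. Loop indices and the numbers of earlier reads depend only on the layer, so they need not be stored.

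The vertices $s_x$ and $t_x$ are the copies, in the first and last layers, of the state with $z_0=0$, $z_i=x_i$ and $E_i=0$ for $1\le i\le d$, $\acc=0$ and $u=\bot$. Put $R_i=2L(q-1)^i$. The machine runs as follows.
\begin{enumerate}
\item For $i=1,\dots,d$: require $z_i\in\Sigma^d$, guess $y_i\in\Sigma^d$, set $E_i\gets2\langle z_i,y_i\rangle$, and then $z_i\gets y_i$.
\item Guess $u\in V_0$. For $\ell=0,\dots,L-1$: run $\textsc{Eval}(1)$, move $u$ along a guessed edge whose label equals $\acc$, and set $\acc\gets0$. At the end set $u\gets\bot$.
\item For $i=1,\dots,d$: guess $x_i'\in\Sigma^d$, require $z_i\in\Pi$ and
\begin{equation}\label{e:test}
E_i-2\langle x_i',z_i\rangle+R_i\|x_i'\|^2=0,
\end{equation}
and set $z_i\gets x_i'$ and $E_i\gets0$.
\end{enumerate}

\noindent$\textsc{Read}(i)$. Let $r$ be the number of earlier calls to $\textsc{Read}(i)$. Guess $g\in\Sigma^d$. Require $z_i\in\Pi$ and $y':=z_i-rg\in\Sigma^d$. Set $z_i\gets z_i+g$ and $E_i\gets E_i+\|g\|^2$. Return $\alpha(\phi_\ell^i(g,y'))$.

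\medskip\noindent$\textsc{Eval}(i)$. If $i=d+1$, add $(-1)^dP_u(z_0,\dots,z_{d-1})$ to $\acc$. Otherwise, for each $\lambda\in\F\setminus\{0\}$:
\begin{quote}
$z_{i-1}\gets\textsc{Read}(i)+\lambda z_{i-1}$\hfill(mask)\\
$\textsc{Eval}(i+1)$\\
$z_{i-1}\gets\lambda^{-1}\big(z_{i-1}-\textsc{Read}(i)\big)$\hfill(unmask)
\end{quote}
Arithmetic in steps 1 and 3 and in \textsc{Read} is over the integers. Arithmetic in \textsc{Eval} is over $\F$. A mask or unmask, together with its read, is a single instruction, so $g$ and $y'$ are not part of the state.

\paragraph{Size.}
Each call to $\textsc{Eval}(1)$ reads register $i$ exactly $2(q-1)^i$ times, so the total is $R_i$. As $L\le q$, we have $R_i<q^{d+2}$. Hence a read always produces $y'+(r+1)g\in\Pi$. Also $q^{d+2}=O(B)$, so $0\le E_i\le(R_i+2)dB^2=O(B^3)$.

The registers take $q^{e(d+1)}=O(B^{D+4d+3})$ values, and the $E_i$ take $O(B^{3d})$. The accumulator and the layer together take $O(q\cdot Lq^d)=O(B)$ values. An instruction guesses an element of $\Sigma^d$, a starting node, or a program edge. The size of the graph, and the time to build it, is therefore $O(SB^{D+8d+4})$. This is $O(SB^{D+10d})$ because $d\ge2$.

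\subsection{Correctness}
Consider a path from $s_x$, and let $y$ be the vector guessed in step 1. Call a read of register $i$ \emph{honest} if $g=x_i$ and $y'=y_i$.

\begin{claim}\label{cl:honest}
On a path from $s_x$ to $t_x$, every read is honest.
\end{claim}
\begin{proof}
We use downward induction on $i$. During step 2, register $i$ is changed only by its own reads and by the masks and unmasks in $\textsc{Eval}(i+1)$. For $i=d$ there are none of the latter. For $i<d$, the reads of register $i+1$ are honest by induction, so a mask and its matching unmask use the same returned value. Between them only $\textsc{Eval}(i+2)$ runs, and it does not change $z_i$. So each unmask restores $z_i$ exactly.

Register $i$ is read only outside calls to $\textsc{Eval}(i+1)$, hence never while it is masked. Let $g_1,\dots,g_{R_i}$ be the guesses made in its reads. After $r$ of them it holds $y_i+g_1+\dots+g_r$. The path ends at $t_x$, so $x_i'=x_i$, and the left side of~\eqref{e:test} is
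\[2\langle x_i,y_i\rangle+\sum_r\|g_r\|^2-2\Big\langle x_i,\,y_i+\sum_rg_r\Big\rangle+R_i\|x_i\|^2=\sum_r\|g_r-x_i\|^2 .\]
This is zero, so every $g_r$ equals $x_i$. It follows that $y'=y_i$ in every read.
\end{proof}

\begin{claim}\label{cl:eval}
If all its reads are honest, a call to $\textsc{Eval}(1)$ adds $T_u(\phi_\ell(x,y))$ to $\acc$.
\end{claim}
\begin{proof}
Let $a_j=\alpha(\phi_\ell^j(x_j,y_j))$. We show by downward induction that $\textsc{Eval}(i)$ adds
\[(-1)^{i-1}P_u(z_0,\dots,z_{i-2},a_i,\dots,a_d).\]
The registers in this expression do not change during the call. The case $i=d+1$ is the definition. For $i\le d$, let $\rho$ be the value of $z_{i-1}$ on entry. Every unmask restores $\rho$, so iteration $\lambda$ adds $(-1)^iP_u(z_0,\dots,z_{i-2},a_i+\lambda\rho,a_{i+1},\dots,a_d)$. Summing with~\eqref{e:line} completes the induction. The case $i=1$ is the claim.
\end{proof}

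\begin{proof}[Proof of Theorem~\ref{t:sim}]
By the two claims, the nodes $u$ on any path from $s_x$ to $t_x$ form an accepting path for $(x,y)$. Conversely, suppose that the program accepts $(x,y)$. Guess this $y$, guess $x_i$ in every read of register $i$ and in step 3, and follow an accepting path. By induction over the instructions, each register $i\ge1$ holds $y_i+rx_i$ after $r$ reads whenever it is unmasked, and each unmask undoes its mask. So all reads are honest and meet their requirements, and $z_0$ returns to $0$. Claim~\ref{cl:eval} allows every chosen program edge, and~\eqref{e:test} holds. The path ends at $t_x$.
\end{proof}

\subsection{An intermediate problem}
All our applications pass through the following problem, which we call \emph{Routed Sum}. Let $G=\Z_{b_1}\times\dots\times\Z_{b_D}$ with all $b_j\le B$, and let $[N]=\{0,\dots,N-1\}$ for a power of two $N$. We are given a permutation $\pi_x$ of $[N]$ for each $x\in G$. We are also given three tables $f_1,f_2,f_3$ on $[N]\times G$, whose entries are blank or are integers in $[-K,K]$, where $K\ge1$. For each $x\in G$, we must decide whether some $\sigma\in[N]$ and $y\in G$ give three nonblank entries with
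\[f_1(\sigma,x)+f_2(\sigma,y)+f_3(\pi_x(\sigma),y-x)=0.\]

\begin{lemma}\label{l:routed}
If $N,K\le B^{O(1)}$, then Routed Sum can be transformed in $\Ot(NB^{D+10d})$ time into Pair-Reach with one pair for each $x\in G$.
\end{lemma}
\begin{proof}
Replace blanks by $3K$, which makes every sum that uses one positive. We use the address maps $x$, $y$ and $y-x$, with coordinate $j$ reduced modulo $b_j$.

We recall the Bene\v{s} network~\cite{Ben64,OT71}. There is a fixed sequence of $O(\log N)$ bit positions such that every permutation of $[N]$ is a composition of permutations $\rho_1,\rho_2,\dots$, where $\rho_j$ either fixes its argument or flips the bit in the $j$th position. The decomposition can be computed in $O(N\log N)$ time. So a program whose nodes store $\sigma$ can replace $\sigma$ by $\pi_x(\sigma)$ in $O(\log N)$ layers. The table of a node says, for each address $x$, whether the current permutation flips $\sigma$. The same applies to $\pi_x^{-1}$.

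Choose $w=O(\log K)$ with $2^w>9K$, and write all entries modulo $2^w$. A node stores $\sigma$ and a counter in $\{0,\dots,5\}$. In the first layer, $\sigma$ is arbitrary and the counter is $0$. For $j=0,\dots,w-1$, the program does the following.
\begin{enumerate}
\item It adds bit $j$ of $f_1(\sigma,x)$ and bit $j$ of $f_2(\sigma,y)$ to the counter.
\item It applies $\pi_x$ to $\sigma$, adds bit $j$ of $f_3(\sigma,y-x)$, and applies $\pi_x^{-1}$.
\item It rejects if the counter is odd, and halves the counter otherwise.
\end{enumerate}
This is binary addition with a carry of at most $2$. The program accepts from $\sigma$ exactly when the sum is divisible by $2^w$, that is, when it is zero. Its length is $O(\log^2B)\le B^{1/D}$ and its size is $\Ot(N)$. Apply Theorem~\ref{t:sim}, keeping the pairs with $x\in G$.
\end{proof}

\section{Lower bounds from Triangle}\label{s:tri}
\begin{reminder}{Theorem~\ref{t:tri}}
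Under Conjecture~\ref{c:tri}, no problem in $\DD$ has a $(1+\delta-\eps,c-\eps)$-algorithm for $c=\frac12+\delta$, or for $c=\delta/\delta^*$ when $\delta\le\delta^*$. Pagh's problems obey the corresponding bounds with update exponent $\delta$ and query exponent $\frac12+\delta$.
\end{reminder}

We treat a weighted generalization. \emph{Exact Triangle} asks whether a graph with integer edge weights has a triangle of a given total weight $\tau$. Coloring edges by differences of vertex labels is adapted from~\cite{JV16}.

\begin{lemma}\label{l:deg}
Consider Exact Triangle in a tripartite graph with parts $U,V,W$ and at most $m$ edges. If every vertex of $U\cup V$ has degree at most $\Delta$, where $m^{\Omega(1)}\le\Delta\le m$, then the problem reduces to $\Delta$ pairs. With no degree assumption, finding all $UV$ edges that lie in a triangle of weight $\tau$ reduces to $m$ pairs.
\end{lemma}
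\begin{proof}
Remove isolated vertices and name the others by positive integers of size $O(m)$. Greedily split each of $U$ and $V$ into $O(m/\Delta)$ buckets, each of total degree at most $2\Delta$. Number the buckets of each part within $[N]$, where $N=O(m/\Delta)$ is a power of two. Let $\beta(\cdot)$ be the bucket number.

Put $B=\lceil(16\Delta)^{1/D}\rceil$ and $G=\Z_B^D$, so that $16\Delta\le|G|=O(\Delta)$. Give each vertex an independent uniform label $h(\cdot)\in G$. For $u\in U$, $v\in V$ and $w\in W$, give the edges $uv$, $uw$ and $vw$ the colors $h(v)-h(u)$, $h(w)-h(u)$ and $h(w)-h(v)$. Two distinct edges between the same two parts have the same color with probability $1/|G|$.

Discard an edge if another edge between the same two parts has the same color and touches a common bucket of $U$ or of $V$. The three edges of a fixed triangle have at most $4\Delta+2\Delta+2\Delta$ possible conflicts. So the triangle survives with probability at least $1/2$.

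The surviving $UV$ edges of color $x$ define a partial injection $\beta(u)\mapsto\beta(v)$. Extend it to a permutation $\pi_x$. Let $Y=m^{O(1)}$ exceed all vertex names and also $3\max|\wt|+|\tau|$. For surviving edges $uv$, $uw$ and $vw$, of colors $x$, $y$ and $z$ respectively, set
\begin{align*}
f_1(\beta(u),x)&=\wt(uv)-\tau+Yu+Y^2v,\\
f_2(\beta(u),y)&=\wt(uw)-Yu+Y^3w,\\
f_3(\beta(v),z)&=\wt(vw)-Y^2v-Y^3w.
\end{align*}
No entry is assigned twice. All other entries are blank.

A surviving triangle $uvw$ of weight $\tau$ gives a solution with $\sigma=\beta(u)$, $x=h(v)-h(u)$ and $y=h(w)-h(u)$. Conversely, the three entries of any solution come from edges $uv$, $u'w$ and $v'w'$ with
\[\big(\wt(uv)+\wt(u'w)+\wt(v'w')-\tau\big)+Y(u-u')+Y^2(v-v')+Y^3(w-w')=0.\]
All four coefficients are smaller than $Y$ in absolute value, so all vanish. The edges therefore form a triangle of weight $\tau$.

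Lemma~\ref{l:routed} gives $O(\Delta)$ pairs in a graph of size $\Ot(N\Delta^{1+10/d})=\Ot(m^{1+10/d})$. Take $d>10/\eta$ and repeat $O(\log m)$ times.

For the second statement, take $\Delta=m$ and one bucket per part. Then each color $x$ belongs to at most one surviving $UV$ edge, and the answer for $x$ concerns that edge alone.
\end{proof}

\begin{lemma}\label{l:split}
From an $m$-edge graph one can build in $\Ot(m)$ time a tripartite graph with $O(m)$ edges, in which all vertices of $U\cup V$ have degree $O(\sqrt m)$. The triangles of the two graphs are in weight preserving bijection. Consequently, Exact Triangle reduces to $\sqrt m$ pairs.
\end{lemma}
\begin{proof}
Order the vertices by degree, as in~\cite{CN85}. A vertex $v$ has at most $\min\{\deg v,\,2m/\deg v\}\le\sqrt{2m}$ later neighbors. Let $r=\lceil\sqrt m\rceil$. The parts $U$ and $W$ contain one copy of each vertex, and $V$ contains $\lceil\deg v/r\rceil$ copies of $v$.

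For each edge $uv$ with $u<v$, add the following edges with its weight. Join $u\in U$ to $v\in W$. Join $u\in U$ to one copy of $v$ in $V$, using each copy at most $r$ times. Join every copy of $u$ in $V$ to $v\in W$.

The degree bounds follow, and each triangle $u<v<w$ appears exactly once. There are $2m$ edges at $U$. The number of $VW$ edges is at most
\[m+\sum_{v:\,\deg v>r}\frac{\deg v}{r}\cdot\frac{2m}{\deg v}\le m+(2m/r)^2\le5m.\]
Now apply Lemma~\ref{l:deg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tri}]
Triangle detection is Exact Triangle with all weights and the target equal to zero. In case 1, Lemma~\ref{l:split} and~\eqref{e:time} give time $O(m^{1+\delta-\eps+\eta})$. Take $\eta<\eps$.

In case 3, apply Lemma~\ref{l:pp} with $k=\Theta(m^{1+\eta})$ and $Q=\Ot(\sqrt m)$. The initial sets take $O(Q^2)=O(k)$ time to write. Preprocessing, the $O(k)$ updates and the $Q$ queries cost $O(k^{1+\delta-\eps})$ in total. For small $\eta$ this is polynomially below $m^{1+\delta}$.

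In case 2, let $\delta'=\delta-\eps\delta^*/2$, $\mu=2\delta'/(\omega-1)$ and $\Delta=m^{1-\mu}$. Since $0<\delta'\le\delta^*$, we have $\mu\le1-\delta'$. We split by degrees in the manner of~\cite{AYZ97}.
\begin{itemize}
\item Triangles with a vertex of degree at most $m^{\delta'}$ are found directly in $\Ot(m^{1+\delta'})$ time.
\item Among the others, consider those with two vertices of degree above $\Delta$. They are found by multiplying an $O(m^\mu)\times O(m^{1-\delta'})$ adjacency matrix by its transpose. Cutting it into square blocks, this takes $m^{1-\delta'+\mu(\omega-1)+o(1)}=m^{1+\delta'+o(1)}$ time.
\item The rest have two vertices of degree at most $\Delta$. Apply Lemma~\ref{l:deg}, with $U$ and $V$ copies of the set of such vertices and $W$ a copy of all vertices. In~\eqref{e:time}, both $1+\delta-\eps$ and $1-\mu+\delta/\delta^*-\eps$ are at most $1+\delta'-\eps/2$.
\end{itemize}
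The total is $m^{1+\delta'+o(1)}$, and $\delta'<\delta$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{t:opt}]
We may assume $\eps\le1/2$. Given a graph of maximum degree $m^\eps$, take three copies of its vertex set and apply Lemma~\ref{l:deg} with $\Delta=2m^\eps$. By~\eqref{e:time}, the time is $O(m^{1+\eta})$ for every $\eta>0$. So Conjecture~\ref{c:low} fails at $\gamma=\eps$.
\end{proof}

\section{Lower bounds from APSP}\label{s:apsp}
\begin{reminder}{Theorem~\ref{t:apsp}}
With preprocessing exponent $1+\delta-\eps$, operation exponent $\delta-\eps$ gives APSP in $O(n^{2+2\delta-\eps})$ time, and operation exponent $\frac12+\delta-\eps$ gives minimum weight triangle in $O(m^{1+\delta-\eps/2})$ time.
\end{reminder}

\begin{proof}
We turn inequalities into equalities by scaling, as in~\cite{VW13}. For integers $a_1,a_2,a_3$, put $A_j=\sum_i\lfloor a_i/2^j\rfloor$. We claim that $a_1+a_2+a_3>0$ if and only if $A_j\in\{1,2,3\}$ for some $j\ge0$. One direction follows from $2^jA_j\le A_0$. For the other, note that $A_j\le0$ once $2^j>\max_i|a_i|$. The last positive $A_j$ satisfies $A_j\le2A_{j+1}+3\le3$. So testing for triangles of positive weight takes logarithmically many Exact Triangle instances on the same graph.

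For minimum weight triangle, apply Lemma~\ref{l:split}, negate the weights, and add a threshold $\theta$ to the $UV$ edges. A positive triangle now exists exactly when the minimum is below $\theta$. Binary search on $\theta$ shows that the problem reduces to $\sqrt m$ pairs. Use~\eqref{e:time} with $\eta=\eps/2$.

APSP takes $O(\log n)$ products $C[u,v]=\min_w(X[u,w]+X'[w,v])$, with a large finite value standing for infinity. In the complete tripartite graph, give $uw$, $vw$ and $uv$ the weights $-X[u,w]$, $-X'[w,v]$ and $\theta_{uv}$. Then $uv$ lies in a positive triangle exactly when $C[u,v]<\theta_{uv}$. The second part of Lemma~\ref{l:deg} lets us binary search for all entries simultaneously. So APSP reduces to $m=\Theta(n^2)$ pairs. Use~\eqref{e:time} with $\eta=\eps/2$.
\end{proof}

\section{Lower bounds from $3$SUM}\label{s:sum}
\begin{reminder}{Theorem~\ref{t:sum}}
A $(1+\delta-\eps,\delta-\eps)$-algorithm for a problem in $\DD$ solves $3$SUM in $O(n^{1+\delta-\eps/2})$ time.
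\end{reminder}

We use linear hashing, as in the reductions to convolution $3$SUM~\cite{Pat10,KPP16}, and we allow one set to be small.

\begin{lemma}\label{l:sum}
Let $|A_1|,|A_2|\le n$ and $|A_3|\le Q$, where $n^{\Omega(1)}\le Q\le n$. Deciding whether $a_1+a_2=a_3$ for some $a_i\in A_i$ reduces to $Q$ pairs.
\end{lemma}
\begin{proof}
Let $B=\lceil Q^{1/D}\log^3n\rceil$ and $R=\lceil(n/Q)\log^3n\rceil$. Choose independent uniformly random primes $b_1,\dots,b_D\in[B/2,B]$ and $b_0\in[R/2,R]$. Let $h:\Z\to G=\prod_{j=1}^D\Z_{b_j}$ and $h_0:\Z\to\Z_{b_0}$ be the residue maps.

A nonzero difference of two input numbers has $O(\log n)$ prime factors. So each $b_j$ with $j\ge1$ divides it with probability $O(\log^2n/B)$, and $b_0$ does with probability $O(\log^2n/R)$. Two distinct numbers thus collide under $h$ with probability $o(1/Q)$, and under $(h_0,h)$ with probability $o(1/n)$. Discard the elements that collide under $h$ within $A_3$, and those that collide under $(h_0,h)$ within $A_1$ or within $A_2$. A fixed solution survives with probability $1-o(1)$.

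Let $N$ be the least power of two with $N\ge b_0$. For surviving elements, and for all $\sigma\in[N]$, set
\[f_1(\sigma,h(a_3))=-a_3,\qquad f_2(h_0(a_1),h(a_1))=a_1,\qquad f_3(h_0(-a_2),h(-a_2))=a_2.\]
Leave the other entries blank. For $x=h(a_3)$ and $\sigma<b_0$, let $\pi_x(\sigma)=(\sigma-a_3)\bmod b_0$. In all other cases let $\pi_x(\sigma)=\sigma$.

Any zero sum of three entries is a solution. Conversely, take a surviving solution and let $\sigma=h_0(a_1)$, $x=h(a_3)$ and $y=h(a_1)$. Then $\pi_x(\sigma)=h_0(-a_2)$ and $y-x=h(-a_2)$, so the three entries sum to zero. Lemma~\ref{l:routed} gives $\Ot(Q)$ pairs in a graph of size $\Ot(nQ^{10/d})$. Take $d$ large and repeat $O(\log n)$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sum}]
Split the input at random into three sets, and repeat $O(\log n)$ times. Apply Lemma~\ref{l:sum} with $Q=n$, and~\eqref{e:time} with $\eta=\eps/2$.
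\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{t:opt}]
We may assume that one number is to be chosen from each of $k$ lists, again by random splitting. Let $k\ge6$ be even with $\eps(k/2-1)\ge2$, and put $m=n^{k/2-1}$. Let $A_1$ be the sumset of the first $k/2-1$ lists and $A_2$ that of the next $k/2-1$. Let $A_3$ be the negated sumset of the last two. By Lemma~\ref{l:sum} and~\eqref{e:time}, the time is $O(m^{1+\eta}+n^2m^{1-\eps+\eta})=O(m^{1+\eta})$. Take $\eta=1/k$.
\end{proof}

\section{The limits of black-box reductions}\label{s:limit}
Let $p\ge1$ and $0\le c\le1$. A \emph{black-box $(p,c,\theta)$-reduction} is an algorithm for triangle detection that may create, update and query instances of $st$-Reach. It is charged $M^p$ for creating an instance whose size stays at most $M$, and $M^c$ for each operation on it. Its total cost must be $O(m^\theta)$. The Triangle reductions to fully dynamic $st$-Reach, here and in~\cite{AV14}, have this form.

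\begin{proposition}
A black-box $(p,c,\theta)$-reduction, with its queries answered by graph search, detects triangles in $O(m^{\theta+\theta(1-c)/p})$ time.
\end{proposition}
\begin{proof}
Every instance has $M=O(m^{\theta/p})$. Creating it or performing an operation on it takes $O(M)$ time. This exceeds the charge by a factor of at most $O(M^{1-c})$.
\end{proof}

For $p=\theta=1+\delta$, the resulting time is $O(m^{2+\delta-c})$. Any $c>1/2+\delta$ therefore gives an $O(m^{3/2-\eps})$ time triangle algorithm for some $\eps>0$. If the reduction is combinatorial, in the informal sense of the BMM conjecture, then that conjecture fails by~\cite{VW18}. So the exponent in case 1 of Theorem~\ref{t:tri} is the best that such reductions can give. Case 2 escapes this limit by using fast matrix multiplication.

Finally, fix $\theta=1+\delta$ and let $c\to1$ or $p\to\infty$. The exponent in the proposition tends to $1+\delta$. Hence a black-box proof of the optimal bound, or of any polynomial bound under arbitrary polynomial preprocessing, would refute Conjecture~\ref{c:tri} for all larger values of $\delta$. Such a proof for every $\delta>0$ would refute it outright.

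\end{document}
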